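# Single Source – All Sinks Max Flows in Planar Digraphs in $O(n\log n)$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic $O(n\log n)$ time algorithm that takes an $n$-vertex planar digraph with nonnegative real capacities and a source $s$, and finds the max $st$-flow value for every sink $t$. Łącki, Nussbaum, Sankowski and Wulff-Nilsen solved this problem in $O(n\log^3 n)$ time, and Gawrychowski and Karczmarz improved their bound to $O(n\log^3 n/\log^2\log n)$. The new bound equals the best one known for a single sink. It yields all-pairs max flow values in $O(n^2\log n)$ time.

In the same time we build a data structure that lists a min $st$-cut-set, for any given $t$, in time linear in its size.

The main tool is a quadratic-time procedure that computes the boundary distances of two plane graphs glued along a path. It tolerates negative lengths. As a by-product, single-source shortest paths in planar digraphs with arbitrary real lengths can be found in $O(n\log n)$ time.

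## 1 Introduction

Max flow has been studied in planar graphs since the problem was first posed. For a planar digraph with one source and one sink, the fastest known algorithms take $O(n\log n)$ time [2, 5].

One often wants the flow values for many pairs of terminals. In undirected planar graphs all of them are encoded by a Gomory–Hu tree, which can be built in near-linear time [3]. They can even be maintained approximately under updates [7]. Planar digraphs have no such tree, and may have $\Theta(n^2)$ distinct flow values [13].

Łącki, Nussbaum, Sankowski and Wulff-Nilsen [13] showed that the $n-1$ values for a fixed source can nevertheless be computed in $O(n\log^3 n)$ time. Their bottleneck is the Dijkstra implementation of Fakcharoenphol and Rao [6] for dense distance graphs. Gawrychowski and Karczmarz [8] accelerated it and obtained $O(n\log^3 n/\log^2\log n)$, which is the best previous bound we know of. Karczmarz [9] later gave oracles for arbitrary pairs under integer capacities. They do not improve the fixed-source bound.

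We solve the fixed-source problem in $O(n\log n)$ time (Theorem 1). Thus the values for all sinks cost asymptotically no more than the best known algorithm spends on one. Running the algorithm from each source gives all-pairs values in $O(n^2\log n)$ time, within one logarithm of the output size.

The cuts come at no extra cost. After $O(n\log n)$ preprocessing we can list a min $st$-cut-set $C$ in $O(1+|C|)$ time (Theorem 2). The structures of [13] need $O(n^{5/3}\log^{2/3}n)$ preprocessing for this query time, or $O(n^{3/2}\log^{3/2}n)$ for query time $O(|C|\log\log n)$.

Our method also solves single-source shortest paths with real, possibly negative, lengths in $O(n\log n)$ time (Theorem 3). Following [6, 12], the best bound we know of was $O(n\log^2 n/\log\log n)$, due to Mozes and Wulff-Nilsen [16]. For integer lengths that are at least $-C$, Karczmarz [9] achieved $O(n\log(nC))$.

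From [13] we take the plan of descending a recursive decomposition while summarizing the exterior of each piece by dual distances. That paper also observed that a dual path can pass the source in only two ways. Dense distance graphs and their Monge structure come from [6], and matrix searching was applied to them in [12]. Testing a flow value by shifting dual lengths along a path is classical; see [5, 15].

Two steps are new. First, we merge the distance matrices of two pieces with $N$ boundary vertices in $O(N^2)$ time. We use neither Dijkstra's algorithm nor multiple-source shortest paths [10]. Instead we run block elimination along the common boundary, and keep the subproblems small by replacing the terminals outside a block with a few proxies. The proxies were suggested by the Monge emulators of Chang and Ophelders [4], although no emulator is built. Second, we find the min cut value of a merged piece by halving the common boundary. This takes the place of the flow fixing procedure used in [13].

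Section 2 fixes notation and constructs the decomposition. Section 3 gives the flow algorithm, assuming the merging procedure, which Section 4 supplies. Section 5 deals with cut-sets and Section 6 with negative lengths. Section 7 lists open problems.

## 2 Preliminaries

The input is a simple planar digraph with $n\ge4$ vertices. Real numbers are only added, subtracted and compared, each at unit cost. Every edge of a plane graph has two opposite *darts*. A *cycle* is a simple directed cycle that does not use both darts of an edge. A closed walk decomposes into cycles and pairs of opposite darts.

### 2.1 Cuts and Duality

Embed the input and complete it to a simple triangulation, giving capacity $0$ to the darts that are not input arcs. Then replace each vertex $v$ by a ring of $\deg(v)$ vertices, one for each incident edge. Ring darts get a capacity $M$ larger than the sum of all input capacities.

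The result is a simple, cubic, 2-connected plane graph $G$ whose vertex set $V$ has size $O(n)$. No min cut between vertices of different rings splits a ring. Hence it suffices to solve the problem in $G$, with $s$ any vertex on the ring of the source.

Let $H$ be the dual of $G$. We identify the faces of $H$ with $V$. A dual dart crosses its primal dart from right to left, and its *length* $\ell$ is the capacity of the primal dart.

Write $\delta(X)$ for the set of edges with exactly one end in $X\subseteq V$. Call $X$ a *side* if $X$ and $V\setminus X$ are both nonempty and induce connected subgraphs. The darts leaving a side $X$ are dual to a cycle $\partial X$, and every cycle of $H$ has this form. Every $st$-cut-set contains all darts leaving some side that includes $s$ but not $t$. By the max-flow min-cut theorem, the max $st$-flow value is therefore the least length of $\partial X$ over these sides.

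We use two published algorithms.

* **Cycle separators** (Miller [14]). Let a simple 2-connected plane graph have $N$ vertices, faces of bounded size, and nonnegative face weights, none above $2/3$ of the total. In $O(N)$ time one can find a simple cycle with $O(\sqrt N)$ edges that has at most $2/3$ of the weight on either side.
* **SMAWK** [1]. A $p\times q$ matrix $A$ is *Monge* if $A_{ij}+A_{i'j'}\le A_{ij'}+A_{i'j}$ whenever $i<i'$ and $j<j'$. Given constant-time access to its entries, all its row minima can be located in $O(p+q)$ time.

### 2.2 Pieces and Recursive Decomposition

We want every piece to be a disk. A *bond carving* [17] is a tree with leaf set $V$ and internal degree three, in which removing any edge splits $V$ into two sides. These sides are the *pieces*. Every piece with more than one vertex is the disjoint union of two smaller pieces, given by the adjacent tree edges.

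**Lemma 1.** *Let $F$ be a connected plane graph with $N\ge2$ vertices and maximum degree at most three. Let its vertices have weights in $[0,3]$ with total $\omega$. In $O(N)$ time we can partition the vertices into two nonempty connected sets, joined by $O(\sqrt N)$ edges, each of weight at most $3\omega/4+3$.*

*Proof.* If $\omega\le12$, the weight bound is vacuous and we cut off a leaf of a spanning tree. So let $\omega>12$. If some bridge has weight at most $3\omega/4$ on both sides, use it.

Otherwise direct each bridge toward its heavier side, and take a 2-edge-connected component $B$ that no bridge leaves. Each part hanging from $B$ weighs less than $\omega/4$. So $B$ is not a single vertex, as that would give $\omega\le3+3\omega/4$. By the degree bound, $B$ is 2-connected and each of its vertices carries at most one hanging part. Add the weight of that part to the vertex, which then weighs less than $\omega/4+3<\omega/2$.

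Subdividing every edge of the dual of $B$ gives a simple 2-connected graph with faces of size at most six. A cycle separator in it splits $B$ into two connected sets. Each hanging part follows its vertex. □

**Lemma 2.** *In $O(n\log n)$ time we can compute a bond carving of $G$ and the cycles $\partial X$ of its pieces, such that $\sum_X|\delta(X)|^2=O(n\log n)$, where $X$ ranges over the pieces.*

*Proof.* We first split $V$ recursively into connected sets by Lemma 1, stopping at singletons. Call the components of $G-W$ the *outer components* of a set $W$. As in [6, 11], we rotate through three weightings, according to the depth of $W$ modulo three:

* At depth $0$, each vertex has weight one.
* At depth $1$, the weight of a vertex is its number of edges in $\delta(W)$.
* At depth $2$, each outer component picks one edge to $W$ and puts a unit of weight on its end in $W$.

The first weighting makes the depth $O(\log n)$, and each level takes $O(n)$ time.

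Suppose $W$ is split into $W_1$ and $W_2$. Let $W_1^+$ consist of $W_1$ and the outer components of $W$ not adjacent to $W_2$, and define $W_2^+$ symmetrically. The outer components of $W_1$ are those just mentioned, together with $V\setminus W_1^+$. So a split raises their number $h$ by at most one, and under the third weighting it leaves at most $3h/4+4$. By induction $h\le22$ at depths divisible by three, and $h\le24$ always.

Now let $W$ have depth divisible by three, and put $\beta=|\delta(W)|$. For some constant $c$, each descendant of $W$ three levels down has at most $3\beta/4+c\sqrt{|W|}$ boundary edges. Together they have at most $\beta+c\sqrt{|W|}$. The squares of their boundary sizes thus sum to at most
$$\bigl(\tfrac34\beta+c\sqrt{|W|}\bigr)\bigl(\beta+c\sqrt{|W|}\bigr)\le\tfrac78\beta^2+O(|W|).$$
Let $S_i$ be the sum of $|\delta(W)|^2$ at depth $i$. Then $S_0=0$, $S_{3i+3}\le\frac78S_{3i}+O(n)$ and $S_{i+1}=O(S_i+n)$. Hence every $S_i$ is $O(n)$.

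Next we build, bottom-up, a tree $T_W$ whose leaves are the vertices of $W$ and its outer components. Every edge of $T_W$ will split $V$ into two sides. For $W=\{v\}$ the tree is a single edge, since $G-v$ is connected.

For $W=W_1\cup W_2$, let $O_1,\dots,O_j$ be the outer components of $W$ adjacent to both parts. Delete the leaf $V\setminus W_1^+$ from $T_{W_1}$ and the leaf $V\setminus W_2^+$ from $T_{W_2}$. Join their former neighbours by a path with $j$ internal nodes, and attach a leaf $O_i$ to the $i$th of these.

Surviving edges split $V$ as before. The new edges split off the sets $O_i$ for $1\le i\le j$, and the sets $W_1^+\cup O_1\cup\dots\cup O_i$ for $0\le i\le j$. These sets and their complements are connected. There are $O(1)$ of them, and their cuts lie in $\delta(W_1)\cup\delta(W_2)$. So $T_V$ is a bond carving that satisfies the bound.

During the splitting we label each edge of $\delta(W)$ with its outer component. This lets us list the new cuts in $O(|W|)$ time. A cut is put in cyclic order by tracing its dual cycle. □

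For a piece $X$, let $H_X$ be the subgraph of $H$ formed by the boundaries of the faces in $X$. It has exactly one further face, its *hole*, which is bounded by $\partial X$.

## 3 Single Source – All Sinks Max Flow

We compute a distance matrix for each piece that avoids $s$, and a slightly richer summary for each piece that contains $s$. The summary of $V\setminus\{t\}$ includes the max $st$-flow value.

### 3.1 Gluing Two Pieces

Let the piece $Z$ be the union of the pieces $X$ and $Y$. The union of $\partial X$, $\partial Y$ and $\partial Z$ is 2-connected and has three faces. It therefore consists of three internally disjoint paths with common ends:

* a path $A$ between $X$ and $V\setminus Z$;
* a path between $Y$ and $V\setminus Z$;
* the *seam* $b_0,\dots,b_k$ between $X$ and $Y$.

Number the seam so that $\partial Z$ runs along $A$ from $b_0$ to $b_k$.

Take disjoint copies of $H_X$ and $H_Y$, and write $b_i'$ for the copy of $b_i$ in $H_Y$. Let $K_i$ be the plane graph obtained by identifying $b_h$ with $b_h'$ for all $h\le i$. Then $K_k$ is $H_Z$ with the seam edges doubled, which affects none of the quantities we compute. In $K_i$ the seam is still slit open beyond $b_i$, and the slit is part of the hole.

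Fix an edge $e$ of $A$. List the vertices of $\partial Z$ in order, starting just after $e$ and using the unprimed copy of $b_k$. Directly after $b_k$, insert
$$b_k,\dots,b_{i+1},\,b'_{i+1},\dots,b'_k ,$$
and call the resulting list $L_i$. Its entries appear in this order around the hole of $K_i$. For $i<k$ the vertex $b_k$ is listed twice in a row.

The next lemma is proved in Section 4.

**Lemma 3.** *Let $K$ be a connected plane graph with real dart lengths. Let $L$ be a list of $N$ vertices in their order around a face, with consecutive repetitions allowed. Suppose that $a_m,\dots,a_1,a_1',\dots,a_m'$ are consecutive entries of $L$, and that identifying each $a_i$ with $a_i'$ gives a graph $K'$ with no negative closed walk. From the distances in $K$ between the entries of $L$, we can compute the distances in $K'$ between the remaining entries in $O(N^2)$ time.*

The *matrix* of a piece $X$ holds the distances in $H_X$ between the vertices of $\partial X$. The matrices of $X$ and $Y$ give the distances in $K_0$ on $L_0$, because a path between the two copies passes through $b_0$. Lemma 3 then gives the matrix of $Z$ in time $O((|\delta(X)|+|\delta(Y)|)^2)$.

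### 3.2 Paths Around the Source

Let $K$ be a connected plane graph with nonnegative lengths $\ell$ and two marked faces, $s$ and the hole. Fix a simple path $\pi$ from $s$ to the hole in the dual of $K$. The last edge that $\pi$ crosses is the *gate*.

A dart of $K$ has *winding* $w=1$ if it is dual to a dart of $\pi$. It has $w=-1$ if it is the reverse of such a dart, and $w=0$ otherwise. Windings add along walks. A cycle $C$ is dual to the darts leaving some set $S$ of faces, so
$$w(C)=[s\in S]-[\text{hole}\in S]\in\{-1,0,1\}. \tag{1}$$
In particular, the winding of a closed walk does not depend on $\pi$. We traverse the boundary of the hole along the darts dual to those entering it. On this walk the gate has winding $1$, and all other darts have winding $0$.

Let $\mu(K)$ be the least length of a cycle of winding $1$. For $0\le\lambda\le\mu(K)$, the lengths $\ell-\lambda w$ admit no negative closed walk, by (1). Write $d_\lambda$ for the distances under these lengths.

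The *summary* of a piece $X\ni s$ consists of a gate, the number $\mu=\mu(H_X)$, and the distances $d_0$ and $d_\mu$ in $H_X$ between the vertices of $\partial X$. For $X=V\setminus\{t\}$ we have $H_X=H$. In that case $\mu$ is the max $st$-flow value, by (1) and Section 2.1.

The next lemma shows that $\pi$ need not be stored, and that the gate can be moved in $O(|\delta(X)|^2)$ time.

**Lemma 4.** *Let $\pi,\pi'$ have gates $e,e'$ in $H_X$, and let them define distances $d_\lambda,d'_\lambda$. If $R$ is the path from $x$ to $y$ along $\partial X$, then*
$$d'_\lambda(x,y)=d_\lambda(x,y)+\lambda[e\in R]-\lambda[e'\in R].$$

*Proof.* Any walk $P$ from $x$ to $y$, followed by the reverse of $R$, is closed. Hence $w(P)-w'(P)=w(R)-w'(R)=[e\in R]-[e'\in R]$. □

Return to Section 3.1 and assume $s\in X$. Since $X$ is connected, we may choose $\pi$ to stay in $X$ until it crosses the edge $e$ of $A$. This one path serves for $H_X$, for $H_Z$ and for every $K_i$. It gives winding $0$ to all darts of $H_Y$.

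Put $\mu_i=\mu(K_i)$. Cycles survive identifications of $b_i$ with $b_i'$, because a cycle through both splits into two cycles, one of winding $1$ if the original had winding $1$. Thus
$$\mu(H_X)=\mu_0\ge\mu_1\ge\dots\ge\mu_k=\mu(H_Z).$$

**Lemma 5.** *Let $x$ precede $y$ in $L_i$. Every simple path in $K_i$ from $x$ to $y$ has winding $-1$ or $0$, and every simple path from $y$ to $x$ has winding $0$ or $1$. Consequently, for $0\le\lambda\le\tau\le\mu_i$,*
$$\begin{aligned}
d_\lambda(x,y)&=\min\{d_0(x,y)+\lambda,\ d_\tau(x,y)\},\\
d_\lambda(y,x)&=\min\{d_0(y,x),\ d_\tau(y,x)+\tau-\lambda\}.
\end{aligned} \tag{2}$$

*Proof.* Everything is trivial if $x$ and $y$ are the same vertex. Otherwise let $P$ be a simple path from $x$ to $y$. Close it into a cycle by a new dart from $y$ to $x$, drawn inside the hole. This divides the hole into two faces. One of them, $F$, is incident to the gate. The other, $F'$, is bounded by the boundary walk from $x$ to $y$ followed by the new dart.

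With $F$ as the hole, the cycle has winding $w(P)$. With $F'$ as the hole, and $\pi$ extended across the new edge, it has winding $w(P)+1$. By (1) both numbers lie in $\{-1,0,1\}$, so $w(P)\in\{-1,0\}$. Reversing paths gives the second claim.

Let $\alpha$ and $\alpha'$ be the least lengths of simple paths from $x$ to $y$ of winding $0$ and $-1$, respectively; either may be infinite. Then $d_\lambda(x,y)=\min\{\alpha,\alpha'+\lambda\}$ throughout $[0,\mu_i]$. Likewise $d_\lambda(y,x)$ has the form $\min\{\gamma,\gamma'-\lambda\}$. Substituting these expressions verifies (2). □

**Lemma 6.** *For $i<k$, with distances taken in $K_i$,*
$$\mu_{i+1}=\min\{\mu_i,\ d_{\mu_i}(b'_{i+1},b_{i+1})+\mu_i\}.$$

*Proof.* A cycle of $K_{i+1}$ is either a cycle of $K_i$ or a simple path of $K_i$ between $b_{i+1}$ and $b'_{i+1}$. By Lemma 5, such a path can have winding $1$ only if it starts at $b'_{i+1}$.

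Let $\gamma$ and $\gamma'$ be the least lengths of simple paths from $b'_{i+1}$ to $b_{i+1}$ of winding $0$ and $1$. Then $\mu_{i+1}=\min\{\mu_i,\gamma'\}$. The second term in the lemma equals $\min\{\gamma+\mu_i,\gamma'\}$, and $\gamma\ge0$. □

### 3.3 Computing a Summary

The *state* of $K_i$ on a sublist of $L_i$ consists of $\mu_i$ and the distances $d_0,d_{\mu_i}$ between the entries of the sublist. Let $L_{i,j}$ denote the sublist $b_j,\dots,b_{i+1},b'_{i+1},\dots,b'_j$.

The first algorithm receives $\mu_h$ and the state of $K_i$ on a sublist that contains $L_{i,h}$. It returns the state of $K_h$ on the entries outside $L_{i,h}$.

Algorithm ADVANCE$(i,h,\mu_h)$. For each $\lambda\in\{0,\mu_h\}$:

1. Compute $d_\lambda$ in $K_i$ by (2), with $\tau=\mu_i$.
2. Apply Lemma 3 to $L_{i,h}$ to obtain $d_\lambda$ in $K_h$.

Step 1 is valid because $\mu_h\le\mu_i$. Step 2 is valid because $\lambda\le\mu_h$. The time is quadratic in the length of the sublist.

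The second algorithm supplies the value that ADVANCE needs. It receives the state of $K_i$ on $L_{i,j}$ and returns $\mu_j$.

Algorithm CUTVALUE$(i,j)$:

1. If $j=i+1$, return the value given by Lemma 6.
2. Let $h=\lfloor(i+j)/2\rfloor$. Restrict the state to $L_{i,h}$ and compute $\mu_h=$ CUTVALUE$(i,h)$.
3. Run ADVANCE$(i,h,\mu_h)$ on $L_{i,j}$, obtaining the state of $K_h$ on $L_{h,j}$.
4. Return CUTVALUE$(h,j)$.

Correctness follows by induction on $m=j-i$. The running time satisfies
$$T(m)=T(\lfloor m/2\rfloor)+T(\lceil m/2\rceil)+O(m^2), \tag{3}$$
so $T(m)=O(m^2)$.

**Lemma 7.** *From the summary of $X$ and the matrix of $Y$, we can compute the summary of $Z=X\cup Y$ in $O((|\delta(X)|+|\delta(Y)|)^2)$ time.*

*Proof.* Move the gate of $X$ to $e$ by Lemma 4. Windings vanish in $H_Y$, so its matrix gives $d_\lambda$ there for every $\lambda$. Adding distances through $b_0$ yields the state of $K_0$ on $L_0$. Compute $\mu_k=$ CUTVALUE$(0,k)$ and run ADVANCE$(0,k,\mu_k)$ on all of $L_0$. The result is the summary of $Z$ with gate $e$. □

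## 4 An Efficient Implementation

It remains to prove Lemma 3. The recursion will use distances that come from no actual graph, so we first isolate the property that we need.

### 4.1 Tables and Zippers

Consider a cyclic sequence of *terminals*, each of which is a *tail* or a *head*. A *chord* $xy$ goes from a tail $x$ to a head $y$ and has a real length $D(x,y)$. Two chords *cross* if their four ends are distinct and interleave. We call $D$ a *table* if
$$D(x,y)+D(x',y')\ge D(x,y')+D(x',y)\quad\text{whenever $xy$ and $x'y'$ cross.} \tag{4}$$
Deleting terminals preserves (4), and so does exchanging the roles of tails and heads.

A *zipper* $I$ of size $m$ is a run of consecutive terminals $z_{-m},\dots,z_{-1},z_1,\dots,z_m$ in which each pair $\{z_{-i},z_i\}$ has one head and one tail. A *link* of length zero leads from the head of each pair to its tail. A *route* is a walk that alternates between chords and links.

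Assume that no closed route is negative. To *close* $I$ is to delete its terminals and give each remaining chord $xy$ the least length of a route from $x$ to $y$.

**Lemma 8.** *Closing a zipper in a table gives a table.*

*Proof.* We can close the links one at a time, from the innermost outward. So it suffices to treat one link, from a head $v$ to an adjacent tail $u$. Since $D(u,v)\ge0$, the new lengths are
$$D'(x,y)=\min\{D(x,y),\ D(x,v)+D(u,y)\}.$$
Let $xy$ and $x'y'$ cross. If both minima are attained by the first term, (4) for $D'$ follows from (4) for $D$. If both are attained by the second, it follows by regrouping the four summands.

Otherwise, by symmetry, the left side of (4) for $D'$ is $D(x,y)+D(x',v)+D(u,y')$. Being adjacent, $u$ and $v$ lie on the same side of $xy$.

* If they lie on the side of $y'$, then $x'v$ crosses $xy$. The sum is at least $D(x,v)+D(u,y')+D(x',y)$.
* If they lie on the side of $x'$, then $uy'$ crosses $xy$. The sum is at least $D(x,y')+D(x',v)+D(u,y)$.

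Both bounds are at least $D'(x,y')+D'(x',y)$. □

An *instance* $(I,\mathcal X,\mathcal Y)$ consists of two tables that agree on a zipper $I$ with no negative closed route. In the first, $I$ is followed by a nonempty sequence $\mathcal X$ of tails. In the second, $I$ is followed by a nonempty sequence $\mathcal Y$ of heads. We write $D$ for both tables.

The task is to find, for all $x\in\mathcal X$ and $y\in\mathcal Y$, the least length $\Phi(x,y)$ of a route from $x$ to $y$ that uses at least one link. There are no chords from $\mathcal X$ to $\mathcal Y$, and no inequality relates a chord out of $\mathcal X$ to a chord into $\mathcal Y$. This lets us shrink the two sequences independently.

### 4.2 Proxies

Let $v_1,\dots,v_m$ be the heads of $I$ and $u_1,\dots,u_m$ its tails, each in their order along $I$.

**Lemma 9.** *In $O(m^2)$ time we can define new tails $p_1,\dots,p_m$ and lengths $D(p_j,v_i)$ such that $I$ followed by $p_m,\dots,p_1$ is a table, and*
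$$D(x,v_i)=\min_j\{D(x,v_j)+D(p_j,v_i)\}\qquad\text{for all }x\in\mathcal X\text{ and all }i. \tag{5}$$

*Proof.* For a tail $x$ outside $I$, put $\Delta_i(x)=D(x,v_{i+1})-D(x,v_i)$. If $x$ precedes $x'$, then $xv_i$ and $x'v_h$ cross exactly when $i<h$. So (4) holds for all pairs of chords from outside $I$ if and only if every $\Delta_i$ is nondecreasing along the outside tails.

Let $x^-$ and $x^+$ be the first and last tails of $\mathcal X$. Define the lengths from $p_j$ by
$$D(p_j,v_j)=0,\qquad
\Delta_i(p_j)=\begin{cases}\Delta_i(x^-)&\text{if } i<j,\\ \Delta_i(x^+)&\text{if } i\ge j.\end{cases}$$
Every $\Delta_i$ is nondecreasing along $p_m,\dots,p_1$, which gives (4) for two new chords.

A new chord $pv_i$ crosses a chord $uv_h$ within $I$ exactly when $v_i$ lies between $u$ and $v_h$ in $I$. In that case (4) reads
$$D(p,v_h)-D(p,v_i)\le D(u,v_h)-D(u,v_i).$$
This inequality holds with $x^+$ or $x^-$ in place of $p$, because the original lengths form a table. If $h>i$, the left side for $p$ is at most that for $x^+$. If $h<i$, it is at most that for $x^-$. So it holds for $p$.

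Finally, every $x\in\mathcal X$ satisfies $\Delta_i(x^-)\le\Delta_i(x)\le\Delta_i(x^+)$. Summing between $j$ and $i$ gives $D(x,v_i)-D(x,v_j)\le D(p_j,v_i)$, with equality when $j=i$. This is (5). □

Symmetrically, we obtain heads $q_1,\dots,q_m$ that can replace $\mathcal Y$, with $D(u_i,y)=\min_l\{D(u_i,q_l)+D(u_l,y)\}$. Let $\mathcal P$ and $\mathcal Q$ be the two sequences of proxies. Apply these identities to the first and last chords of a route. This gives
$$\Phi(x,y)=\min_{j,l}\{D(x,v_j)+\Phi(p_j,q_l)+D(u_l,y)\}. \tag{6}$$

We can evaluate (6) quickly without knowing anything about the structure of $\Phi$. By (4), the matrix $D(x,v_j)$ is Monge once its columns are reversed. It stays Monge when an arbitrary number is added to each column. So for fixed $l$, one SMAWK call finds $\min_j\{D(x,v_j)+\Phi(p_j,q_l)\}$ for all $x$.

Then, for fixed $x$, one call on the matrix $D(u_l,y)$, with rows indexed by $y$, minimizes over $l$ for all $y$. The total time is $O((m+|\mathcal X|+|\mathcal Y|)^2)$.

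### 4.3 Closing a Zipper

Algorithm THROUGH$(I,\mathcal X,\mathcal Y)$:

1. If $m=1$, return $\Phi(x,y)=D(x,v_1)+D(u_1,y)$.
2. Construct the proxies $\mathcal P$ and $\mathcal Q$.
3. Let $I_1$ consist of the $\lfloor m/2\rfloor$ innermost pairs of $I$, and $I_2$ of the others. Let $\mathcal U$ be the tails of $I_2$ and $\mathcal V$ its heads.
4. Compute $\Phi_1=$ THROUGH$(I_1,\mathcal U\cup\mathcal P,\mathcal V\cup\mathcal Q)$, keeping the inherited cyclic orders.
5. Put $D'=\min\{D,\Phi_1\}$ on $\mathcal U\times\mathcal V$, on $\mathcal P\times\mathcal V$ and on $\mathcal U\times\mathcal Q$.
6. Compute $\Phi_2=$ THROUGH$(I_2,\mathcal P,\mathcal Q)$ with the lengths $D'$.
7. Put $\Phi=\min\{\Phi_1,\Phi_2\}$ on $\mathcal P\times\mathcal Q$, and return the values given by (6).

**Lemma 10.** *Algorithm THROUGH solves an instance in $O((m+|\mathcal X|+|\mathcal Y|)^2)$ time.*

*Proof.* Step 1 is correct because $D(u_1,v_1)\ge0$. By Lemma 9, we have tables on $I\cup\mathcal P$ and on $I\cup\mathcal Q$. Delete $\mathcal V$ from the first and $\mathcal U$ from the second. What remains is the input of step 4, which is therefore an instance.

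Step 5 computes the result of closing $I_1$ in each of the tables on $I\cup\mathcal P$ and $I\cup\mathcal Q$. By Lemma 8 both results are tables, and in both $I_2$ is a zipper. Its closed routes expand to closed routes of $I$ of the same length. So the input of step 6 is an instance too.

A route from $\mathcal P$ to $\mathcal Q$ that uses only links of $I_1$ is accounted for by $\Phi_1$. Any other route is cut by its links of $I_2$ into parts whose optimal lengths are given by $D'$, so it is accounted for by $\Phi_2$. With (6), this proves correctness.

Apart from the recursive calls, the algorithm takes the stated time. Both recursive calls have at most $2m$ outside tails and at most $2m$ outside heads. Their cost thus obeys (3) and is $O(m^2)$. □

*Proof of Lemma 3.* Replace each entry $a$ of $L$ by a tail $a^+$ followed by a head $a^-$. Let chord lengths be distances in $K$.

Think of the terminals as pendant vertices attached inside the face by edges of length zero. By planarity, the shortest paths for two crossing chords share a vertex. Exchanging their suffixes proves (4), as in [6].

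The terminals of $a_m,\dots,a_1,a_1',\dots,a_m'$ form a zipper $I$ of size $2m$, with links $a_i^-\to a_i'^+$ and $a_i'^-\to a_i^+$. Every route gives a walk of $K'$ of the same length, so no closed route is negative. Conversely, cut a walk of $K'$ wherever it passes between the two copies of an identified vertex. This gives a route that is no longer than the walk.

The required distances are thus $\min\{D,\Phi\}$, where $\mathcal X$ and $\mathcal Y$ are the tails and heads outside $I$. Lemma 10 computes them in $O(N^2)$ time. □

This completes the ingredients of our main result.

**Theorem 1.** *Let a planar digraph have $n$ vertices, nonnegative real capacities and a source $s$. The max $st$-flow values for all sinks $t\ne s$ can be computed deterministically in $O(n\log n)$ time.*

*Proof.* Compute the carving of Lemma 2 and root it at the leaf $s$. For a singleton piece $X$, the graph $H_X$ is a triangle and is handled in constant time.

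Going up the tree, compute the matrices of all pieces that avoid $s$, as in Section 3.1. Going down from $\{s\}$, compute the summaries of all pieces that contain $s$, by Lemma 7. For each $t$, read off the value $\mu$ from the summary of $V\setminus\{t\}$.

Each piece takes part in at most two gluings. The total time is therefore $O(n\log n+\sum_X|\delta(X)|^2)=O(n\log n)$. □

## 5 Reporting Min Cut Sets

We now store a path with each distance and a cycle with each value $\mu$. A walk is represented by the sequence of input arcs to which its darts are dual; all other darts are omitted. The sequence is a null pointer, a single arc, or a node pointing to two nonempty sequences. Concatenation takes constant time, and a sequence can be listed in time linear in its length.

To keep the stored walks simple, replace each dart length $c$ by the pair $(c,2)$, ordered lexicographically, and put $\varepsilon=(0,1)$. The algorithm works unchanged in this ordered group. We make one modification: summaries and states hold $d_\tau$ for $\tau=\mu-\varepsilon$ in place of $d_\mu$.

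Lemmas 4 and 5 already cover this case. Lemma 6 becomes
$$\mu_{i+1}=\min\{\mu_i,\ d_\tau(b'_{i+1},b_{i+1})+\tau\}.$$
Indeed, in its proof we now have $\gamma\ge2\varepsilon$, and so $\gamma+\tau>\mu_i$.

For $0\le\lambda\le\tau$, every nonempty closed walk has positive length under $\ell-\lambda w$. Hence every walk that attains a distance is a simple path. The stored walks are maintained as follows.

* Moving the gate changes no shortest path. Forming $K_0$ needs at most one concatenation per entry.
* In (2), keep the path of the smaller term. That path is simple, so Lemma 5 bounds its winding. Its length under $\ell-\lambda w$ is therefore at most that term, and it is a shortest path.
* If $\mu_{i+1}<\mu_i$, the path stored for $d_\tau(b'_{i+1},b_{i+1})$ has winding $1$ and becomes the new cycle. Otherwise keep the old cycle.
* In THROUGH, every chord within the zipper carries an actual walk. A route whose first or last chord has an end outside the zipper is recorded by the zipper ends of these chords and the actual walk in between. Steps 1, 5 and 6 and the minimum in step 7 then need $O(1)$ concatenations per entry.
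* In (6), reuse for $\Phi(x,y)$ the record of the minimizing $\Phi(p_j,q_l)$. Suppose that route first reaches $v$ and last leaves $u$. By (5) and its counterpart, $D(x,v)\le D(x,v_j)+D(p_j,v)$ and $D(u,y)\le D(u,q_l)+D(u_l,y)$. So the same walk from $v$ to $u$ gives an optimal route from $x$ to $y$. In Lemma 3, its two end chords are actual walks, and we append them.

The overhead is constant per computed entry. The cycle stored for $V\setminus\{t\}$ is dual to a min $st$-cut of $G$. That cut splits no ring, so its input arcs are exactly a min $st$-cut-set of the input. We have proved the following.

**Theorem 2.** *For a planar digraph with $n$ vertices, nonnegative real capacities and a source $s$, a data structure can be built in $O(n\log n)$ time and space that, given $t\ne s$, lists a min $st$-cut-set $C$ in $O(1+|C|)$ time.*

## 6 Shortest Paths with Negative Lengths

Let the input now be a planar digraph with real lengths and a root $r$. Let $\Lambda$ be the sum of the absolute values of the lengths. Complete the input to a simple triangulation $H$, giving missing darts a length greater than $2\Lambda$. This creates no new negative cycle, and the unreachable vertices are those at distance greater than $\Lambda$.

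The dual of $H$ is cubic and 2-connected, so Lemma 2 applies to it. Let $s$ be a face incident to $r$, and compute the matrices of all pieces that avoid $s$. Section 3.1 did not use the signs of the lengths, except to rule out negative closed walks.

We detect such walks along the way. Triangles are checked directly, and forming $K_0$ creates none. THROUGH reaches the links in step 1 from the innermost outward. At that moment $D(u_1,v_1)$ is the least length of a route between the ends of the current link that uses only earlier links. So a negative closed walk exists exactly when one of these values is negative, and we stop at the first one.

Suppose there is none. The matrix of $V\setminus\{s\}$ gives the distances from $r$ to the vertices of the face $s$. We pass distances down the tree using one more lemma.

**Lemma 11.** *Consider a table on a zipper $I$ of size $m$ with no negative closed route, and an arbitrary real number $a(v)$ for each head $v$. Let $z(v)$ be the minimum, over heads $v'$, of $a(v')$ plus the length of a possibly empty route from $v'$ to $v$. All values $z(v)$ can be computed in $O(m^2)$ time.*

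*Proof.* For $m=1$ we have $z=a$. Otherwise split $I$ into $I_1$ and $I_2$ as before, and proceed as follows.

1. Solve the problem on $I_1$. Extend the results by one link and one chord to the heads of $I_2$, and take minima with $a$.
2. Close $I_1$, using Lemma 10, and solve the problem on $I_2$ with the values from step 1.
3. Extend those results by one link and one chord to the heads of $I_1$, take minima with $a$, and solve on $I_1$ again.

Step 2 gives $z$ on $I_2$, as one sees by cutting a route at its first head in $I_2$. Step 3 gives $z$ on $I_1$, as one sees by cutting a route at its last link of $I_2$, if it has one. The time is at most $T(m)=3T(\lceil m/2\rceil)+O(m^2)=O(m^2)$. □

Let $Z=X\cup Y$ avoid $s$, and suppose that we know the distances in $H$ from $r$ to $\partial Z$. A shortest path from $r$ to a seam vertex meets $\partial Z$, and stays in $H_Z$ after its last visit there. Apply Lemma 11 to the zipper of the seam in $K_0$, with
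$$a(v)=\min_{x\in\partial Z}\{\operatorname{dist}_H(r,x)+\operatorname{dist}_{K_0}(x,v)\}.$$
For $i\ge1$, the distance to $b_i$ is the smaller value of $z$ at its two heads. So we obtain the distances to $\partial X$ and $\partial Y$ in $O((|\delta(X)|+|\delta(Y)|)^2)$ time. Every vertex of $H$ lies on the boundary of a singleton piece, and Lemma 2 bounds the total time.

**Theorem 3.** *In a planar digraph with $n$ vertices and real arc lengths, one can deterministically detect a negative cycle or compute all distances from a given vertex in $O(n\log n)$ time.*

## 7 Concluding Remarks

The max flow values from one source to all sinks of a planar digraph can be found in $O(n\log n)$ time. Any further speedup would also improve the best known bound for a single min $st$-cut.

Over all pairs, Theorem 2 produces min cut-sets in $O(n^2\log n+\sum_C|C|)$ time. This answers the question in [13] of whether their bound for that task can be improved. Their question of whether all-pairs values can be found in $O(n^2)$ time remains open, now by a single logarithmic factor. It would also be interesting to know whether the merging procedure speeds up max flow with multiple sources and multiple sinks.
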